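\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\vr}{\varrho}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

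\title[Landau damping for spherical galaxies]{Nonlinear Landau damping for spherical galaxies via the stable manifold method}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that each of the standard spherical equilibria $f_0$ of the three-dimensional gravitational Vlasov--Poisson system is the limit of an infinite-dimensional family of solutions that undergo Landau damping. The equilibria include the King models and the polytropes of index $1\le k<7/2$. Along these solutions the density and the gravitational field converge to those of $f_0$ at the rate $e^{-t^\beta}$, where $\beta<1$ can be taken arbitrarily close to $1$, while the distribution function converges only weakly. The asymptotic profile can be prescribed in a dense subspace of the perturbations with zero average on the invariant tori. There is no external potential, and neither symmetry nor smallness of the profile is assumed. We solve the problem with data at $t=+\infty$ and make no claim of asymptotic stability for an open set of initial data.
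\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

We study the gravitational Vlasov--Poisson system
\begin{equation}\label{VP}\tag{VP}
\begin{cases}
\partial_t f+v\cdot\nabla_x f-\nabla\Phi_f\cdot\nabla_v f=0,\\
\Delta\Phi_f=\rho[f]:=\int_{\R^3} f\,\de v,\qquad \Phi_f\to0\ \text{ as }|x|\to\infty .
\end{cases}
\end{equation}
The unknown $f(t,z)\ge 0$ is the density of stars at the point $z=(x,v)\in\R^3\times\R^3$.

Throughout the paper $f_0$ is a non-zero, spherically symmetric, compactly supported steady state of the form
$$
f_0=F(E),\qquad E(z):=\tfrac12|v|^2+\Phi_0(x),\qquad \Phi_0:=\Phi_{f_0},\qquad \rho_0:=\rho[f_0].
$$
We assume that, for some $E_0<0$,
\begin{equation}\label{H}\tag{H}
\begin{minipage}{0.85\textwidth}
$F$ is continuous and vanishes on $[E_0,\infty)$. On $(-\infty,E_0)$ it is real analytic with $F'<0$, and $F'$ is H\"older continuous on $[\min E-1,E_0)$.
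\end{minipage}
\end{equation}
This covers the King models $F=(e^{E_0-E}-1)_+$ and the polytropes $F=(E_0-E)_+^k$ with $1\le k<7/2$; see \cite{BT,Rein}.

\subsection{Well-posedness and stability}
Non-negative, compactly supported $C^1$ data give rise to unique global solutions of \eqref{VP} \cite{Pf,Sch}. The linear stability of equilibria with $F'<0$ goes back to Antonov \cite{An} and to Doremus, Feix and Baumann \cite{DFB}; see also \cite{GL}. Their nonlinear orbital stability was proved by Lemou, M\'ehats and Rapha\"el \cite{LMR}. These results rest on conserved quantities, so they do not say whether the field of a perturbed galaxy ever settles down.

\subsection{Landau damping}
Lynden-Bell \cite{LB1,LB2} proposed that galaxies relax without collisions, by the mechanism that Landau had found in plasmas. The distribution function develops finer and finer oscillations, and these cancel in the macroscopic fields.

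Near spatially \emph{homogeneous} equilibria this is now well understood. The first nonlinear result is due to Caglioti and Maffei \cite{CM}, who constructed damped solutions by prescribing their behaviour at $t=+\infty$; see also \cite{HV,BCR}. The Cauchy problem was solved by Mouhot and Villani \cite{MV} and revisited in \cite{BMM}. Wave operators in the sharp Gevrey class were constructed in \cite{IPWW}.

Much less is known near \emph{inhomogeneous} equilibria, whose particles are trapped. Linear damping has been proved for some plasma equilibria \cite{Des} and for the Hamiltonian mean field model \cite{FHR}. It has also been proved for radial perturbations of small shells around a point mass \cite{HRSS,HS}, and \cite{HRSS} shows that undamped linear oscillations can occur as well. At the nonlinear level, Chaturvedi and Luk \cite{ChL} proved phase mixing for small radial data in an external Kepler potential, on a long but finite time interval. To our knowledge, even the analogue of the Caglioti--Maffei theorem has remained open:

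\begin{quote}
\emph{Is there a solution of \eqref{VP}, made of bound stars and with a time-dependent field, that relaxes by phase mixing to a given stable galaxy?}
\end{quote}

We show that the answer is yes for every equilibrium satisfying \eqref{H}, and that such solutions are abundant.

\subsection{Main results}
Let $\cT:=v\cdot\nabla_x-\nabla\Phi_0\cdot\nabla_v$, and let $S_t=(X_t,V_t)$ be the flow of this vector field.

\begin{defn}\label{def:profile}
Let $0<\gamma<1$. A \emph{wave packet} is a function $A\in C_c^\infty(\{E<E_0\})$ of Gevrey class $1/\gamma$ such that $\cT A=i\omega A$, where $\omega$ is real-valued and real analytic near $\supp A$, and
$$
\cT\omega=0,\qquad \nabla_v\omega\neq0\qquad\text{on }\supp A .
$$
We denote by $\cG_\gamma$ the space of real parts of finite sums of wave packets.
\end{defn}

Gevrey class $1/\gamma$ means that $|\partial^jA|\le C^{|j|+1}(|j|!)^{1/\gamma}$ for all multi-indices $j$. For $g\in\cG_\gamma$ we write
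$$
g(t):=g\circ S_{-t},\qquad f_*(t):=f_0+g(t),\qquad \rho_g(t):=\rho[g(t)].
$$

\begin{thm}\label{thm:main}
There is an absolute constant $\beta_0\in(0,1)$ with the following property. Let $f_0$ satisfy \eqref{H}, let $\beta_0<\beta<\gamma<1$, and let $g\in\cG_\gamma$ be such that $f_0+g\ge0$. Then there are constants $T,C\ge1$ and a locally Lipschitz solution $f\ge0$ of \eqref{VP} on $[T,\infty)$, supported in $\{E\le E_0/2\}$, such that
\begin{equation}\label{main1}
\|f(t)-f_*(t)\|_{L^\infty}+\|\rho[f(t)]-\rho_0\|_{L^\infty}+\|\nabla\Phi_f(t)-\nabla\Phi_0\|_{L^\infty}\le Ce^{-t^\beta}
\end{equation}
and
\begin{equation}\label{main2}
\|\nabla_z f(t)\|_{L^\infty}\le Ct .
\end{equation}
Any two solutions with these properties agree for large $t$. If $F\in C^1$, then $f\in C^1$. Moreover,
$$
f(t)=f_*(t)\circ Y_t\qquad\text{on }\{E\le E_0/2\},
$$
where $Y_t$ is a volume preserving $C^1$ embedding that tends to the identity in $C^1$ as $t\to+\infty$.
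\end{thm}

\begin{rem}
The condition $f_0+g\ge0$ is used only to make $f$ non-negative. It holds for all small multiples of any $g\in\cG_\gamma$. When $F\in C^1$, the solution extends to all $t\in\R$ by \cite{Pf,Sch}. We have not tried to optimise $\beta_0$.
\end{rem}

A profile that mixes must be orthogonal to the functions that are invariant under $S_t$. The next theorem says that, up to closure, there is no other restriction.

\begin{thm}\label{thm:dense}
Let $f_0$ satisfy \eqref{H} and let $0<\gamma<1$. Then $\cG_\gamma$ is a dense subspace of the orthogonal complement of $\ker\cT$ in $L^2(\{E<E_0\};\R)$. The set of $g\in\cG_\gamma$ with $\rho_g\not\equiv0$ is also dense in this complement.
\end{thm}

The condition $\rho_g\not\equiv0$ excludes the trivial case in which $f_*$ is itself a solution, with a static field.

\begin{cor}\label{cor:damping}
Under the assumptions of Theorem \ref{thm:main}, suppose that $\rho_g\not\equiv0$. Then $\Phi_f$ is not constant in time on any half-line. As $t\to+\infty$,
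$$
f(t)\rightharpoonup f_0\ \text{ weakly in }L^2,\qquad \|f(t)-f_0\|_{L^2}\to\|g\|_{L^2}>0 .
$$
Different profiles give different solutions. For every $\varepsilon>0$ there are solutions of this kind with $\|f(t)-f_0\|_{L^\infty}\le\varepsilon$ throughout a half-line.
\end{cor}

\begin{rem}
The density statement concerns asymptotic profiles, not initial data. Whether all data near $f_0$ relax is a different question, which we leave open. Theorem \ref{thm:main} holds whether or not the linearised system has oscillating modes.
\end{rem}

\subsection{Strategy of the proof}
We adapt the method by which Ciampa and Luc\`a \cite{CiL} constructed solutions of the non-resistive MHD equations that relax to a prescribed equilibrium. In their Lyapunov--Perron scheme the transported unknown is integrated from $t=+\infty$ along the Lagrangian flow of the current iterate, which avoids a loss of derivatives. The iterates are bounded in a strong norm and converge in a weak one, with a weight in time. Lagrangian Lyapunov--Perron schemes also appear in \cite{LZ,LWZ}, and the idea of solving the Vlasov equation from infinity is that of \cite{CM}.

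In our setting this gives an equation for the density perturbation $\vr=\rho[f]-\rho_0$,
\begin{equation}\label{scheme}
\vr=\rho_g+K\vr+Q(\vr).
\end{equation}
Here $K$ is linear, $Q$ is of higher order, and both involve only the future of the time at which they are evaluated. In \cite{CiL,CM} the linear terms are absorbed by means of an exponential weight. No such weight is available here. Indeed, the time Fourier transform of $\rho_g$ has compact support, so $\rho_g$ cannot decay exponentially unless it vanishes. We use the weight $e^{t^\beta}$, for which $K$ is large. On the other hand, $Q$ gains a factor $e^{-ct^\beta}$, so we can afford to lose any power of $t$ in inverting $1-K$.

The operator $K$ has two parts. The first is the response of the equilibrium $f_0$. We invert it exactly, and Antonov's inequality shows that this costs a power of the time lag. The second is the response of the oscillating profile $g(t)$. It contains $\nabla_z g(t)$, which grows like $t$, and it is responsible for the echoes of \cite{MV}.

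The main new point is that this second part is nevertheless small. Acting on fields, it gains a quarter of a derivative by velocity averaging, uniformly in $t$; a related smoothing effect is used in \cite{HR}. At the price of a fraction of a derivative, it also gains a negative power of $t$, because $g(t)$ oscillates in $v$. Interpolating gives the factor $t^{-1/16}$ with no loss of derivatives. The weight restricts the relevant time lags to about $t^{1-\beta}$, so this factor beats all the polynomial losses once $\beta$ is close to $1$.

\section{Notations}

\subsection{Some basic notation}
Implicit constants, and the exponent $C$ in $t^C$, may depend on $f_0,g,\beta,\gamma$. They never depend on $t$ or on the large integer $T$. The letter $p$ denotes an \emph{absolute} exponent, which may increase from line to line. We write $[\,\cdot\,]_\alpha$ for the H\"older seminorm, and $G_\vr:=\nabla\Delta^{-1}\vr$ for the field generated by a density $\vr$.

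For $0<\beta<1$, $\nu>0$ and $t\ge1$ we have
\begin{equation}\label{weight}
\int_t^\infty(1+s-t)^pe^{-\nu s^\beta}\de s\lesssim t^{(p+1)(1-\beta)}e^{-\nu t^\beta},
\end{equation}
and the same holds for sums over integers. Indeed, $s^\beta-t^\beta\gtrsim t^{\beta-1}(s-t)$ for $t\le s\le2t$, and $s^\beta-t^\beta\gtrsim s^\beta$ for $s\ge 2t$.

We let $Z_\nu$ be the space of continuous functions $\vr$ on $[T,\infty)\times\R^3$ that vanish outside the ball $\{\Phi_0\le E_0/2\}$ and satisfy
$$
\|\vr\|_{Z_\nu}:=\sup_{t\ge T}e^{\nu t^\beta}\|\vr(t)\|_{L^\infty}<\infty .
$$

\subsection{The equilibrium}
The potential $\Phi_0$ is a strictly increasing function of $r=|x|$. Define $R$ by $\Phi_0(R)=E_0$. We have $\rho_0=h(\Phi_0)$, where
$$
h(u)=4\pi\int_0^\infty F(u+w)\sqrt{2w}\,\de w .
$$
By \eqref{H}, $h$ is of class $C^2$, and it is analytic for $u<E_0$. Hence $\Phi_0\in C^3(\R^3)$ is analytic for $r<R$, and $\rho_0(R)=\rho_0'(R)=0$. Write $\Phi_0=U(q)$ with $q=r^2$. Then $U\in C^3([0,\infty))$ is analytic on $[0,R^2)$. The circular and epicyclic frequencies
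\begin{equation}\label{freq}
\Omega^2:=2U',\qquad \kappa^2:=4(qU)''=\Omega^2+\rho_0
\end{equation}
are strictly positive.

We set $\cD:=\{E\le E_0/4\}$ and $\cD_1:=\{E\le E_0/2\}$. These are compact connected $C^3$ domains, invariant under $S_t$. On them, $C^1$ bounds imply Lipschitz bounds.

Put $F'=0$ on $[E_0,\infty)$, and let $\alpha\in(0,1/3]$ be a H\"older exponent for $F'$ in \eqref{H}. For each $x$, the set $\{v:|E-E_0|\le\delta\}$ has measure $O(\delta)$. Therefore
\begin{equation}\label{modulus}
\sup_x\int_{\R^3}\sup_{|e|\le\delta}|F'(E+e)-F'(E)|\,\de v\lesssim\delta^\alpha,\qquad 0<\delta\le1 .
\end{equation}

\subsection{Two classical tools}
The first is Antonov's inequality, in the form proved in \cite{LMR}. It is stated there as the non-negativity of the Hessian of the reduced Hamiltonian, under assumptions weaker than \eqref{H}.

\begin{lem}[\cite{LMR}]\label{lem:Antonov}
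Let $\Pi$ be the orthogonal projection of $L^2(|F'(E)|\de z)$ onto the functions of $E$. For every $\varphi\in\dot H^1(\R^3)$,
$$
\int|\varphi-\Pi\varphi|^2|F'(E)|\,\de z\le\int|\nabla\varphi|^2\de x .
$$
\end{lem}

The second is the velocity averaging lemma of DiPerna and Lions.

\begin{lem}[\cite{DL}]\label{lem:average}
Let $u,u_0,u_1\in L^2(\R_t\times\R^3_x\times\R^3_v)$ be supported in $|v|\le M$, and suppose that $\partial_tu+v\cdot\nabla_xu=u_0+\dive_vu_1$. Then
$$
\|\rho[u]\|_{H^{1/4}(\R\times\R^3)}\le C_M\big(\|u\|_{L^2}+\|u_0\|_{L^2}+\|u_1\|_{L^2}\big).
$$
\end{lem}

\section{Stable manifold analysis}

From here to the end of Section \ref{sec:iteration} we fix $0<\beta<\gamma<1$ and $g\in\cG_\gamma$.

\subsection{Dynamical preliminaries}
We need bounds for the unperturbed flow that hold uniformly up to the radial and circular orbits.

\begin{lem}\label{lem:flow}
On $\cD$ we have $|DS_t|\lesssim(1+|t|)^4$ and $|D^2S_t|\lesssim(1+|t|)^{13}$.
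\end{lem}

\begin{proof}
Along an orbit, $q=|X_t|^2$ and $X=X_t$ satisfy
\begin{equation}\label{qeq}
\ddot q=4E-4(qU)'(q),\qquad \ddot X=-\Omega^2(q)X .
\end{equation}
Their variations with respect to the initial point therefore satisfy
\begin{equation}\label{variation}
\delta\ddot q+\kappa^2(q)\,\delta q=4\,\delta E,\qquad \delta\ddot X+\Omega^2(q)\,\delta X=-2U''(q)\,\delta q\,X .
\end{equation}
We claim that the propagators of the two homogeneous equations are $O(1+|t-s|)$, uniformly on $\cD$. This is clear if $q$ is constant.

Otherwise $q$ is periodic, since the first equation in \eqref{qeq} has a strictly convex potential. The function $\dot q$ solves $\ddot y+\kappa^2y=0$ and has two zeros per period. By Sturm comparison, the period lies in a fixed compact subset of $(0,\infty)$. Thus both equations are Hill equations with uniformly bounded monodromy matrices $M\in SL_2(\R)$.

Each of them has a non-zero solution that is bounded on $\R$, namely $\dot q$ or a component of $X$. Hence $|\operatorname{tr}M|\le2$. By the Cayley--Hamilton theorem, $M^n=c_nM-c_{n-1}I$, where the $c_n$ are Chebyshev polynomials of the second kind evaluated at $\frac12\operatorname{tr}M$. Since $|c_n|\le|n|$, the claim follows.

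For a unit initial variation, \eqref{variation} now gives $|\delta q|\lesssim(1+|t|)^2$, and then $|\delta X|+|\delta\dot X|\lesssim(1+|t|)^4$. The second variation solves the linearised equation with a source that is quadratic in $DS_t$. Duhamel's formula gives the bound on $D^2S_t$.
\end{proof}

\begin{lem}\label{lem:mixing}
For $t\ge1$ and $j\le2$ we have $\|\nabla_z^jg(t)\|_{L^\infty}\lesssim t^j$. Moreover, for some $c>0$,
\begin{equation}\label{mixing}
\|\rho_g(t)\|_{L^\infty}\lesssim e^{-ct^\gamma},\qquad \|\rho[g(t)w]\|_{L^2(\R^3)}\lesssim t^{-1}\|w\|_{H^1(\cD)} .
\end{equation}
\end{lem}

\begin{proof}
It suffices to consider one packet, for which $A\circ S_{-t}=e^{-i\omega t}A$. The derivative bounds are immediate. The second estimate in \eqref{mixing} follows from
$$
\int e^{-i\omega t}Aw\,\de v=\frac1{it}\int e^{-i\omega t}\dive_v\Big(Aw\frac{\nabla_v\omega}{|\nabla_v\omega|^2}\Big)\de v .
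$$
For the first, use a Gevrey partition of unity to reduce to a small set on which some $\partial_{v_j}\omega$ does not vanish. Replace $v_j$ by $\omega$ as a variable of integration. This change of variables is analytic, so it preserves the Gevrey class, uniformly in the other variables. After $N$ integrations by parts in $\omega$ we obtain the bound $C^{N+1}(N!)^{1/\gamma}t^{-N}$. Choose $N$ to be the integer part of a small multiple of $t^\gamma$.
\end{proof}

\subsection{The Lyapunov--Perron formula}
Given a time-dependent field $G$ on $\R^3$ and $s\ge t$, define vector fields on $\cD$ by
\begin{equation}\label{defB}
B_G(t,s,z):=-DS_{t-s}(S_{s-t}z)\big(0,G(s,X_{s-t}(z))\big),\qquad \xi_G(t):=\int_t^\infty B_G(t,s)\,\de s .
\end{equation}
They are divergence-free in $z$, because $S_t$ preserves volume. Lemma \ref{lem:flow}, the invariance of the measure and the boundedness of $\cD$ give
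\begin{equation}\label{Bbound}
\|B_G(t,s)\|_{W(\cD)}\lesssim(1+s-t)^p\|G(s)\|_{W(\R^3)}
\end{equation}
when $W$ is any of the spaces $L^2$, $L^6$, $L^\infty$, $H^1$, $C^{1/2}$, $C^1$.

We look for the density perturbation in the closed set
$$
\cB:=\big\{\vr\in Z_1:\ \|\vr\|_{Z_1}\le1,\ \ [\vr(t)]_\alpha\le e^{t^\beta/3}\ \text{ for all }t\ge T\big\}.
$$
By potential theory, for every $\vr\in Z_1$,
\begin{equation}\label{field1}
\|G_\vr(t)\|_{C^{1/2}}\lesssim e^{-t^\beta}\|\vr\|_{Z_1}.
\end{equation}
If $\vr\in\cB$, interpolation and the Schauder estimates also give
\begin{equation}\label{field2}
\|G_\vr(t)\|_{C^1}\lesssim\|\vr(t)\|_{C^{\alpha/2}}\lesssim e^{-t^\beta/3}.
\end{equation}
For $\vr\in\cB$, let $\Psi_{t,s}$ be the flow, from time $t$ to time $s$, of
$$
\dot X=V,\qquad \dot V=-\nabla\Phi_0(X)-G_\vr(s,X).
$$

\begin{prop}\label{prop:LP}
If $T$ is large enough, the following holds for all $\vr\in\cB$ and $t\ge T$. The maps $Y_{t,s}:=S_{t-s}\circ\Psi_{t,s}$ converge in $C^1(\cD_1)$, as $s\to\infty$, to a volume preserving embedding $Y_t$, and
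\begin{equation}\label{Ybound}
\sup_{s\ge t}|Y_{t,s}-\mathrm{id}|\lesssim t^Ce^{-t^\beta},\qquad \sup_{s\ge t}|DY_{t,s}-I|\lesssim t^Ce^{-t^\beta/3}.
\end{equation}
The limit
\begin{equation}\label{fdef}
f^\vr(t,z):=\lim_{s\to\infty}f_*(s,\Psi_{t,s}z)
\end{equation}
exists for every $z$. It equals $f_*(t,Y_tz)$ on $\cD_1$ and vanishes for $E(z)>2E_0/3$, and $\|\nabla_zf^\vr(t)\|_{L^\infty}\lesssim t$. Finally, $f^\vr$ solves \eqref{VP} if
\begin{equation}\label{fixed}
\vr=N(\vr):=\rho[f^\vr]-\rho_0 .
\end{equation}
\end{prop}

\begin{proof}
Along $\Psi$ we have $\dot E=-V\cdot G_\vr$. By \eqref{field1}, for large $T$ the energy of a trajectory varies by at most $|E_0|/20$ while it is in $\cD$. So trajectories that start in $\cD_1$ stay in $\cD$, and those that start in $\{E>2E_0/3\}$ never meet $\supp f_*(s)$.

On $\cD_1$, differentiation gives
\begin{equation}\label{Yode}
\partial_sY_{t,s}=B_{G_\vr}(t,s,Y_{t,s}),\qquad Y_{t,t}=\mathrm{id}.
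\end{equation}
By \eqref{weight} and \eqref{Bbound}--\eqref{field2},
\begin{equation}\label{Bint}
\int_t^\infty\|B_{G_\vr}(t,s)\|_{L^\infty}\de s\lesssim t^Ce^{-t^\beta},\qquad
\int_t^\infty\|B_{G_\vr}(t,s)\|_{C^1}\de s\lesssim t^Ce^{-t^\beta/3}.
\end{equation}
Gronwall's lemma gives \eqref{Ybound} and the convergence in $C^1$. The limit has Jacobian one and is $C^1$-close to the identity, so it is an embedding.

Since $f_*(s)\circ S_{s-t}=f_*(t)$, we have $f_*(s,\Psi_{t,s}z)=f_*(t,Y_{t,s}z)$. This proves the formula for $f^\vr$, and the Lipschitz bound follows from Lemma \ref{lem:mixing}. By \eqref{fdef} and the group property, $f^\vr$ is constant along the trajectories of $\Psi$. It therefore solves the Vlasov equation with the field $\nabla\Phi_0+G_\vr$. Under \eqref{fixed}, this is its own field.
\end{proof}

To first order, $Y_t-\mathrm{id}$ equals $\xi_{G_\vr}(t)$. We therefore set
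\begin{equation}\label{defK}
K\vr(t):=\rho\big[\xi_{G_\vr}(t)\cdot\nabla_zf_*(t)\big],\qquad Q(\vr):=N(\vr)-\rho_g-K\vr .
\end{equation}
With these definitions \eqref{fixed} becomes \eqref{scheme}, and $Q(0)=0$.

Note that $\xi\cdot\nabla_zf_*=F'(E)\,\xi\cdot\nabla_zE+\xi\cdot\nabla_zg(t)$. Hence \eqref{weight}, \eqref{modulus}, \eqref{Bbound}, \eqref{field1} and Lemma \ref{lem:mixing} show that $K\vr$ is continuous, with
\begin{equation}\label{KHolder}
[K\vr(t)]_\alpha\lesssim t^Ce^{-t^\beta}\|\vr\|_{Z_1}\lesssim\|\vr\|_{Z_1}.
\end{equation}
This does not require $\vr$ to be continuous.

\section{Linear estimates}

The goal of this section is to invert $1-K$.

\begin{prop}\label{prop:linear}
There is an absolute constant $\beta_0<1$ such that the following holds if $\beta>\beta_0$ and $T$ is large enough. For every $\sigma\in Z_{1+\alpha/2}$ there is a unique $\vr\in Z_1$ with $\vr=\sigma+K\vr$, and
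$$
\|\vr\|_{Z_1}\lesssim\|\sigma\|_{Z_{1+\alpha/2}} .
$$
\end{prop}

We work with fields rather than densities. Let $\cH\subset L^2(\R^3;\mathbb C^3)$ be the closed subspace of gradients, and write $\xi=(\xi^x,\xi^v)$. Since $\xi_G$ is divergence-free,
$$
\rho[\xi_G\cdot\nabla_zf_*]=\dive_x\rho[f_*\xi_G^x].
$$
Hence $G_{K\vr}=(\cK_0+\cK_1)G_\vr$, where
\begin{equation}\label{defcK}
\cK_0G:=\nabla\Delta^{-1}\dive\rho[f_0\,\xi^x_G],\qquad \cK_1G:=\nabla\Delta^{-1}\dive\rho[g(t)\,\xi^x_G].
\end{equation}
The operator $\nabla\Delta^{-1}\dive$ is bounded on every $H^m(\R^3)$.

For integers $n\ge T$ and real $m\ge0$, put
$$
|G|_{n,m}:=\|G\|_{L^2([n,n+1];H^m(\R^3))},\qquad \cS_{n,m}(G):=\sum_{l\ge n}(1+l-n)^p\,|G|_{l,m}.
$$
Composing two bounds of the form $|\,\cdot\,|_{n,m'}\lesssim\cS_{n,m}(\cdot)$ gives a third one, with a larger absolute $p$. All the fields below decay faster than any power of $t$.

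\subsection{The response of the equilibrium}

\begin{lem}\label{lem:resolvent}
We have $(1-\cK_0)^{-1}=1+\cR$, where
$$
\cR G(t)=\int_0^\infty\mathsf r(\tau)G(t+\tau)\,\de\tau,\qquad \|\mathsf r(\tau)\|_{\cH\to\cH}\lesssim(1+\tau)^5 .
$$
\end{lem}

\begin{proof}
For $G=\nabla\varphi$ we have $B_G\cdot\nabla_zf_0=|F'(E)|\,(\cT\varphi(s))\circ S_{s-t}$. Thus $\cK_0G(t)=\int_0^\infty\mathsf k(\tau)G(t+\tau)\de\tau$, with
$$
\mathsf k(\tau)\nabla\varphi=\nabla\Delta^{-1}\rho\big[|F'|\,e^{\tau\cT}\cT\varphi\big].
$$
The operator $\cT$ is skew-adjoint on $L^2(|F'|\de z)$, whose scalar product we denote by $(\cdot,\cdot)$. In this space $\|\cT\varphi\|\lesssim\|\nabla\varphi\|_{L^2}$. It follows that $\mathsf k$ is uniformly bounded and strongly continuous on $\cH$.

Let $\hat{\mathsf k}(\lambda)=\int_0^\infty e^{-\lambda\tau}\mathsf k(\tau)\de\tau$ for $\re\lambda>0$. Then
$$
\langle\hat{\mathsf k}(\lambda)\nabla\varphi,\nabla\psi\rangle_{L^2}=-\big((\lambda-\cT)^{-1}\cT\varphi,\psi\big)=\big((\lambda^2-\cT^2)^{-1}\cT\varphi,\cT\psi\big).
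$$
In the second equality we wrote $(\lambda-\cT)^{-1}=(\lambda+\cT)(\lambda^2-\cT^2)^{-1}$. The term that is odd in $\cT$ vanishes, because the reflection $v\mapsto-v$ fixes $\varphi$ and $\psi$ and anticommutes with $\cT$. Since $|\lambda^2+y^2|\ge|\lambda|\re\lambda$ for real $y$, we obtain
\begin{equation}\label{khat}
\|\hat{\mathsf k}(\lambda)\|\lesssim(|\lambda|\re\lambda)^{-1}.
\end{equation}

Now let $\|\nabla\varphi\|_{L^2}=1$, and let $\mu$ be the spectral measure of $\varphi$ for the self-adjoint operator $-i\cT$. Functions of $E$ lie in $\ker\cT$, so Lemma \ref{lem:Antonov} gives $\mu(\R\setminus\{0\})\le1$. Let $\tilde\mu$ be the probability measure that agrees with $\mu$ away from $0$. Its second moment is $\|\cT\varphi\|^2\le C$, and
$$
d(\lambda):=\langle(1-\hat{\mathsf k}(\lambda))\nabla\varphi,\nabla\varphi\rangle_{L^2}=1-\int\frac{y^2\,\de\mu(y)}{\lambda^2+y^2}=\int\frac{\lambda^2\,\de\tilde\mu(y)}{\lambda^2+y^2}.
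$$
We have
$$
\re\frac{\lambda}{\lambda^2+y^2}=\frac{\re\lambda}2\Big(\frac1{|\lambda-iy|^2}+\frac1{|\lambda+iy|^2}\Big)\ge\frac{\re\lambda}{|\lambda|^2+y^2}.
$$
Jensen's inequality then gives $|d(\lambda)|\ge|\lambda|\re\lambda/(|\lambda|^2+C)$. By the Lax--Milgram lemma, $1-\hat{\mathsf k}(\lambda)$ is invertible whenever $\re\lambda>0$. We use this lower bound when $|\lambda|\re\lambda\lesssim1$, and \eqref{khat} otherwise, to get
$$
\|(1-\hat{\mathsf k}(\lambda))^{-1}\|\lesssim 1+(\re\lambda)^{-2}.
$$

Let $\mathsf r=\sum_{j\ge1}\mathsf k^{*j}$. This series converges locally uniformly, grows at most exponentially, and satisfies $\mathsf r=\mathsf k+\mathsf k*\mathsf r=\mathsf k+\mathsf r*\mathsf k$. The Laplace transform of $\mathsf r-\mathsf k$ is $\hat{\mathsf k}^2(1-\hat{\mathsf k})^{-1}$. It is holomorphic for $\re\lambda>0$, and it is $O((\re\lambda)^{-4}|\lambda|^{-2})$ for $\re\lambda\le1$. Inverting it along the line $\re\lambda=(1+\tau)^{-1}$ gives the bound on $\mathsf r$. The convolution identities show that $1+\cR$ is a two-sided inverse of $1-\cK_0$.
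\end{proof}

\subsection{The response of the oscillating profile}

\begin{lem}\label{lem:gain}
For $j=0,1$ we have $|\cK_jG|_{n,1/4}\lesssim\cS_{n,0}(G)$.
\end{lem}

\begin{proof}
The values of $G$ before time $n$ do not affect the left-hand side, so we set them equal to zero. Let $w$ be either $f_0$ or $g(t)$, and put $\eta:=w\,\xi_G$. The function $w$ is bounded uniformly in $t$, is supported in $\cD$, and solves $(\partial_t+\cT)w=0$. By \eqref{Bbound},
$$
\|\eta(t)\|_{L^2}\lesssim\cS_{n,0}(G)\qquad\text{for }n-1\le t\le n+2 .
$$
Differentiating \eqref{defB} along $S_t$ gives
$$
(\partial_t+\cT)\xi_G=\big(\xi_G^v,\,-\nabla^2\Phi_0\,\xi_G^x+G\big).
$$
This holds for smooth $G$, and hence in the sense of distributions by density. From the first component we obtain
$$
\partial_t\eta^x+v\cdot\nabla_x\eta^x=\eta^v+\sum_{i=1}^3\partial_{v_i}\big(\partial_i\Phi_0\,\eta^x\big).
$$
Let $\chi(t)$ be a cut-off equal to $1$ on $[n,n+1]$ and supported in $(n-1,n+2)$. Apply Lemma \ref{lem:average} to $\chi\eta^x$, and use \eqref{defcK}.
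\end{proof}

No derivative of $g(t)$ entered this proof, which is why the constant does not depend on $n$.

\begin{lem}\label{lem:echo}
We have $|\cK_1G|_{n,1/8}\lesssim n^{-1/16}\,\cS_{n,1/8}(G)$.
\end{lem}

\begin{proof}
Fix $s\ge t$ and consider the linear map $G(s)\mapsto\rho[g(t)B^x_G(t,s)]$. By \eqref{Bbound}, its norm from $L^2$ to $L^2$ is $O((1+s-t)^p)$. By \eqref{Bbound} and \eqref{mixing}, its norm from $H^1$ to $L^2$ is $O(t^{-1}(1+s-t)^p)$. Interpolating and then integrating in $s$, we find
$$
|\cK_1G|_{n,0}\lesssim n^{-1/8}\,\cS_{n,1/8}(G).
$$
The conclusion follows from Lemma \ref{lem:gain} and the inequality $|\,\cdot\,|_{n,1/8}\le|\,\cdot\,|_{n,0}^{1/2}\,|\,\cdot\,|_{n,1/4}^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
\emph{Step 1. Solving for the field.}
Lemma \ref{lem:resolvent} gives $|\cR G|_{n,0}\lesssim\cS_{n,0}(G)$. Since $\cR=\cK_0(1+\cR)$, Lemma \ref{lem:gain} improves this to $|\cR G|_{n,1/4}\lesssim\cS_{n,0}(G)$. Together with Lemma \ref{lem:echo}, we obtain
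\begin{equation}\label{keybound}
|(1+\cR)G|_{n,1/8}\lesssim\cS_{n,1/8}(G),\qquad |(1+\cR)\cK_1G|_{n,1/8}\lesssim n^{-1/16}\cS_{n,1/8}(G).
\end{equation}
Fix an absolute exponent $p$ for which \eqref{keybound} holds, and define
$$
\beta_0:=1-\frac1{16(p+1)} .
$$
Let $\cX_\nu$ be the Banach space of $\cH$-valued functions with norm $\sup_{n\ge T}e^{\nu n^\beta}|G|_{n,1/8}$. We use $\nu=1$ and $\nu=1+\alpha/4$. By \eqref{weight} and \eqref{keybound},
$$
\|(1+\cR)\cK_1\|_{\cX_\nu\to\cX_\nu}\lesssim\sup_{n\ge T}n^{(p+1)(1-\beta)-1/16}.
$$
If $\beta>\beta_0$ and $T$ is large, this operator norm is at most $1/2$.

The equation $G=G_\sigma+\cK_0G+\cK_1G$ is equivalent to
\begin{equation}\label{Geq}
G=(1+\cR)G_\sigma+(1+\cR)\cK_1G .
\end{equation}
Normalise $\|\sigma\|_{Z_{1+\alpha/2}}=1$, so that $\|G_\sigma(t)\|_{H^1}\lesssim e^{-(1+\alpha/2)t^\beta}$. By \eqref{weight} and \eqref{keybound}, the first term in \eqref{Geq} is bounded in $\cX_\nu$ for $\nu=1+\alpha/4$. Hence \eqref{Geq} has a solution with $\|G\|_{\cX_\nu}\lesssim1$.

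\emph{Step 2. Recovering the density.}
Put $\vr:=\sigma+\rho[\xi_G\cdot\nabla_zf_*]$. Then $G=G_\vr$, and so $\vr=\sigma+K\vr$. Since $|\nabla_zf_*(t)|\lesssim t$, the bound \eqref{Bbound} gives
$$
\|\vr(t)\|_{L^a}\lesssim\|\sigma(t)\|_{L^\infty}+t\int_t^\infty(1+s-t)^p\|G(s)\|_{L^a}\de s,\qquad a=2,6,\infty .
$$
As $\vr$ is supported in a fixed ball, we also have $\|G\|_{L^6}\lesssim\|\vr\|_{L^2}$ and $\|G\|_{L^\infty}\lesssim\|\vr\|_{L^6}$. Using these inequalities in turn, together with \eqref{weight}, we arrive at
$$
\|\vr(t)\|_{L^\infty}\lesssim t^Ce^{-(1+\alpha/4)t^\beta}\lesssim e^{-t^\beta}.
$$
Since $\sigma$ and $K\vr$ are continuous, $\vr\in Z_1$.

\emph{Step 3. Uniqueness.}
If $\vr\in Z_1$ and $\vr=K\vr$, then $G_\vr\in\cX_1$ is a fixed point of $(1+\cR)\cK_1$. Hence $G_\vr=0$, and so $\vr=0$.
\end{proof}

\section{Nonlinear estimates for the remainder}

\begin{lem}\label{lem:Q}
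If $T$ is large enough, then for all $\vr,\tilde\vr\in\cB$ and $t\ge T$,
$$
\|Q(\vr)(t)-Q(\tilde\vr)(t)\|_{L^\infty}\lesssim t^Ce^{-(1+\alpha)t^\beta}\|\vr-\tilde\vr\|_{Z_1}.
$$
\end{lem}

\begin{proof}
Fix $t\ge T$ and $z\in\cD_1$. We abbreviate
$$
Y_s=Y_{t,s}z,\qquad Y=Y_tz,\qquad B_s=B_{G_\vr}(t,s,\cdot),\qquad \xi=\xi_{G_\vr}(t,z),
$$
and mark with a tilde the corresponding objects for $\tilde\vr$. Put $\delta:=e^{-t^\beta}\|\vr-\tilde\vr\|_{Z_1}$.

By \eqref{weight}, \eqref{Bbound} and \eqref{field1},
\begin{equation}\label{Bdiff}
\int_t^\infty\|B_s-\tilde B_s\|_{C^{1/2}}\,\de s\lesssim t^C\delta .
\end{equation}
Gronwall's lemma, applied to \eqref{Yode} with the help of \eqref{Bint}, gives
\begin{equation}\label{Ydiff}
\sup_{s\ge t}|Y_s-\tilde Y_s|\lesssim t^C\delta .
\end{equation}
Next, \eqref{Yode} implies
\begin{align*}
Y-\tilde Y-(\xi-\tilde\xi)={}&\int_t^\infty\big(B_s(Y_s)-B_s(\tilde Y_s)\big)\de s\\
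&+\int_t^\infty\big((B_s-\tilde B_s)(\tilde Y_s)-(B_s-\tilde B_s)(z)\big)\de s .
\end{align*}
The first integral is $O(t^Ce^{-t^\beta/3}\delta)$ by \eqref{Bint} and \eqref{Ydiff}. The second is $O(t^Ce^{-t^\beta/2}\delta)$ by \eqref{Ybound} and \eqref{Bdiff}. Thus
\begin{equation}\label{second}
|Y-\tilde Y-(\xi-\tilde\xi)|\lesssim t^Ce^{-t^\beta/3}\delta .
\end{equation}

By \eqref{defK}, the quantity we have to bound is the integral in $v$ of
$$
f_*(t,Y)-f_*(t,\tilde Y)-\nabla_zf_*(t,z)\cdot(\xi-\tilde\xi).
$$
This expression vanishes outside $\cD_1$. By Taylor's formula, Lemma \ref{lem:mixing}, \eqref{Ybound}, \eqref{Ydiff} and \eqref{second}, the contribution of $g(t)$ is $O(t^Ce^{-t^\beta/3}\delta)$. In the same way,
$$
E(Y)-E(\tilde Y)=\nabla_zE(z)\cdot(\xi-\tilde\xi)+O(t^Ce^{-t^\beta/3}\delta).
$$
Finally,
$$
\big|F(E(Y))-F(E(\tilde Y))-F'(E(z))\big(E(Y)-E(\tilde Y)\big)\big|\lesssim t^C\delta\,\sup_e|F'(E(z)+e)-F'(E(z))|,
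$$
where the supremum is over $|e|\lesssim t^Ce^{-t^\beta}$. By \eqref{modulus}, the integral in $v$ of the right-hand side is $O(t^Ce^{-\alpha t^\beta}\delta)$. Since $\alpha\le1/3$, the lemma follows.
\end{proof}

\section{The iterative scheme}\label{sec:iteration}

Assume now that $\beta_0<\beta<\gamma$. For $\vr\in\cB$, let $\Theta(\vr)\in Z_1$ be the solution of
\begin{equation}\label{Theta}
\Theta(\vr)=\rho_g+Q(\vr)+K\Theta(\vr)
\end{equation}
given by Proposition \ref{prop:linear}. The scheme is $\vr^{(0)}=0$, $\vr^{(n+1)}=\Theta(\vr^{(n)})$.

\begin{prop}\label{prop:fixed}
If $T$ is large enough, then $\Theta$ maps $\cB$ into itself and is a contraction for the norm of $Z_1$. The iterates converge to the unique $\vr\in\cB$ with $\vr=N(\vr)$.
\end{prop}

\begin{proof}
Since $\gamma>\beta$, \eqref{mixing} shows that $\|\rho_g\|_{Z_{1+\alpha/2}}\to0$ as $T\to\infty$. By Lemma \ref{lem:Q},
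$$
\|Q(\vr)-Q(\tilde\vr)\|_{Z_{1+\alpha/2}}\lesssim\Big(\sup_{t\ge T}t^Ce^{-\alpha t^\beta/2}\Big)\|\vr-\tilde\vr\|_{Z_1},
$$
and $Q(0)=0$. So $\Theta$ is well defined. The constant in Proposition \ref{prop:linear} does not depend on $T$. Hence, for large $T$,
$$
\|\Theta(0)\|_{Z_1}\le\tfrac12,\qquad \|\Theta(\vr)-\Theta(\tilde\vr)\|_{Z_1}\le\tfrac12\|\vr-\tilde\vr\|_{Z_1}.
$$
In particular $\|\Theta(\vr)\|_{Z_1}\le1$.

For the H\"older bound, rewrite \eqref{Theta} as
\begin{equation}\label{Theta2}
\Theta(\vr)=N(\vr)+K\big(\Theta(\vr)-\vr\big).
\end{equation}
By Proposition \ref{prop:LP}, $N(\vr)(t)$ has Lipschitz norm $O(t)$. With \eqref{KHolder}, this gives $[\Theta(\vr)(t)]_\alpha\lesssim t$. This is at most $e^{t^\beta/3}$ for $t\ge T$ when $T$ is large. Thus $\Theta(\cB)\subset\cB$.

The set $\cB$ is closed in $Z_1$, so the iterates converge to the unique fixed point of $\Theta$ in $\cB$. By \eqref{Theta2}, this fixed point satisfies $\vr=N(\vr)$. Conversely, a solution of $\vr=N(\vr)$ in $\cB$ is fixed by $\Theta$, by the uniqueness in Proposition \ref{prop:linear}.
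\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\emph{Step 1. Existence.}
Apply Proposition \ref{prop:fixed} with an exponent $\beta'\in(\beta,\gamma)$ in place of $\beta$. Let $\vr$ be the fixed point and set $f:=f^\vr$. By Proposition \ref{prop:LP}, $f$ solves \eqref{VP}, is supported in $\cD_1$, satisfies \eqref{main2}, and has the stated representation in terms of $Y_t$.

The function $f$ is non-negative by \eqref{fdef}, because $f_*(s)=(f_0+g)\circ S_{-s}\ge0$. It is the transport of $f(T)$ by a $C^1$ flow. Hence it is locally Lipschitz in $(t,z)$, and of class $C^1$ if $F\in C^1$.

By \eqref{Ybound},
$$
\|f(t)-f_*(t)\|_{L^\infty}\lesssim t^Ce^{-t^{\beta'}}\lesssim e^{-t^\beta}.
$$
The other two bounds in \eqref{main1} follow from $\vr\in\cB$ and \eqref{field1}.

\emph{Step 2. Uniqueness.}
Let $f$ be any solution with the properties in the statement, and fix $\beta''\in(\beta_0,\beta)$. By \eqref{main1} and \eqref{main2}, for large $T$ the function $\vr=\rho[f]-\rho_0$ belongs to the set $\cB$ defined with the exponent $\beta''$. The solution $f$ is constant along the trajectories of $\Psi$, and $f(s)-f_*(s)\to0$ uniformly. Therefore $f=f^\vr$ and $\vr=N(\vr)$. By Proposition \ref{prop:fixed}, this determines $f$ on $[T,\infty)$. \qed

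\section{Proof of Theorem \ref{thm:dense}}

Let $\mathbf L=x\wedge v$ and $L=|\mathbf L|$. We work on the set
$$
\Gamma:=\{z:\ E<E_0,\ \ e_3\wedge\mathbf L\ne0,\ \text{ and the orbit of $z$ is not circular}\},
$$
which is open and has full measure in $\{E<E_0\}$.

\emph{Step 1. The frequencies.}
Put $P(q):=8qU(q)$, so that $P''=2\kappa^2>0$. On an orbit in $\Gamma$, the variable $q=r^2$ oscillates between two values $0<q_-<q_+<R^2$. In terms of divided differences,
\begin{equation}\label{qdot}
\dot q^2=8Eq-4L^2-P(q)=(q-q_-)(q_+-q)\,P[q_-,q,q_+],
\end{equation}
and $L^2=2q_-q_+U[q_-,q_+]$. Substitute $q=\frac12(q_++q_-)+\frac12(q_+-q_-)\cos u$. The radial period, and the angle swept during one period, become
$$
\mathsf T=2\int_0^\pi\frac{\de u}{\sqrt{P[q_-,q,q_+]}},\qquad \mathsf A=2\int_0^\pi\frac{L\,\de u}{q\sqrt{P[q_-,q,q_+]}} .
$$
These formulas show that $\Omega_1:=2\pi/\mathsf T$ and $\Omega_2:=\mathsf A/\mathsf T$ extend to symmetric analytic functions of $(q_-,q_+)$ on the whole square $(0,R^2)^2$. On the diagonal they equal $\kappa$ and $\Omega$ respectively.

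Let $k\in\Z^2\setminus\{0\}$ and $\omega_k:=k_1\Omega_1+k_2\Omega_2$. We claim that $k_1\kappa+k_2\Omega$ is not constant on $0<r<R$. Since $\rho_0(R)=\rho_0'(R)=0$, formula \eqref{freq} gives
$$
\kappa(R)=\Omega(R),\qquad \kappa'(R)=\Omega'(R)=-\frac{3\Omega(R)}{2R}\ne0 .
$$
If the combination were constant, its derivative at $R$ would give $k_1+k_2=0$. Then $\kappa-\Omega$ would be constant, hence zero, which contradicts $\rho_0>0$. This proves the claim.

By symmetry, the two partial derivatives $\partial_\pm\omega_k:=\partial\omega_k/\partial q_\pm$ agree on the diagonal. By the claim, neither vanishes identically. By analyticity, both are non-zero on an open set of full measure.

\emph{Step 2. Non-degeneracy in $v$.}
We show that $\nabla_v\omega_k\ne0$ at every point of an orbit on which both $\partial_+\omega_k$ and $\partial_-\omega_k$ are non-zero.

The numbers $q_\pm$ are simple roots of \eqref{qdot}. Hence $\de q_\pm$ is a non-zero multiple of $2q_\pm\de E-\de(L^2)$. In particular, $z\mapsto(q_-,q_+)$ is a submersion on $\Gamma$. Let $v_\perp\ne0$ be the component of $v$ orthogonal to $x$. We have $\nabla_vE=v$ and $\nabla_vL^2=2qv_\perp$, so
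$$
\nabla_v\omega_k=c_+\,\partial_+\omega_k\,(q_+v-qv_\perp)+c_-\,\partial_-\omega_k\,(q_-v-qv_\perp),\qquad c_\pm\ne0 .
$$
If $v\ne v_\perp$, the two vectors in parentheses are linearly independent. If $v=v_\perp$, then $q$ equals $q_+$ or $q_-$, and exactly one of the two vectors vanishes. In both cases $\nabla_v\omega_k\ne0$.

\emph{Step 3. Density.}
We use the classical angle variables of a central field \cite{BT}. Let $\tau$ be the time elapsed since a passage through the pericentre. Let $\phi$ be the polar angle of that pericentre in the orbital plane, measured from $e_3\wedge\mathbf L$. Then
$$
\theta_1:=\Omega_1\tau,\qquad \theta_2:=\phi+\Omega_2\tau
$$
are well defined modulo $2\pi$, and $\cT\theta_j=\Omega_j$. The functions $(E,\mathbf L,\theta_1,\theta_2)$ are analytic coordinates on $\Gamma$. In these coordinates, Lebesgue measure has a density that does not depend on $\theta$.

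For $k\ne0$, let $O_k$ be the set of values $(E,\mathbf L)$ taken on $\Gamma$ at which both $\partial_\pm\omega_k$ are non-zero. By Step 1 it is open and has full measure. By Step 2, for every $\chi\in C_c^\infty(O_k)$ of Gevrey class $1/\gamma$,
$$
A=\chi(E,\mathbf L)\,e^{ik\cdot\theta}
$$
is a wave packet with frequency $\omega_k$. Such functions $\chi$ are dense in $L^2(O_k)$. Expanding in Fourier series in $\theta$, we see that these packets span a dense subspace of the functions with zero mean in $\theta$. Since $\omega_k\ne0$ almost everywhere for $k\neq 0$, that space is $(\ker\cT)^\perp$.

Conversely, every $g\in\cG_\gamma$ satisfies $g(t)\rightharpoonup0$ by \eqref{mixing}. Hence $g$ is orthogonal to every function that is invariant under $S_t$. This proves the first assertion.

\emph{Step 4. Profiles with non-zero density.}
Take $g=\chi\cos\theta_1$, with $\chi\ge0$ non-zero and supported in $O_{(1,0)}$. As a function of $\theta_1$, the variable $q$ is even and strictly increasing on $(0,\pi)$. Therefore
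$$
\int|x|^2\rho_g(0,x)\,\de x=\int q\,\chi\cos\theta_1\,\de z<0 .
$$
So the profiles with $\rho_g\equiv0$ form a proper linear subspace of $\cG_\gamma$, and its complement in $\cG_\gamma$ is dense. \qed

\section{Proof of Corollary \ref{cor:damping}}

Suppose that $\Phi_f$ is constant in time on a half-line. By \eqref{main1} it equals $\Phi_0$ there. Then $f-f_*$ is transported by $S_t$ and tends to zero uniformly, so it vanishes. It follows that $\rho_g(t)=0$ for all large $t$. But $\rho_g(t,x)$ is the real part of a finite sum of integrals $\int e^{-i\omega t}A\,\de v$, with $\omega$ bounded on $\supp A$. It is therefore real analytic in $t\in\R$, and so $\rho_g\equiv0$. This contradicts the assumption.

The flow $S_t$ preserves all the $L^a$ norms, and $g(t)\rightharpoonup0$. Hence \eqref{main1} and the uniform compactness of the supports give the two limits in the statement. They also give
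$$
f(t)\circ S_t-f_0\to g\quad\text{uniformly},
$$
so the solution determines its profile.

Finally, replace $g$ by a non-zero multiple so small that $f_0+g\ge0$ and $\|g\|_{L^\infty}\le\varepsilon/2$. By \eqref{main1}, the corresponding solution satisfies $\|f(t)-f_0\|_{L^\infty}\le\varepsilon$ for all large $t$. \qed

\end{document}
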